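\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{The poset Ramsey number of the hypercube is superlinear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem*{Remark*}{Remark}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\begin{abstract}
Let $R(Q_n,Q_n)$ be the least $N$ such that every two-coloring of the subsets of an $N$--element set contains a monochromatic induced copy of the Boolean lattice $Q_n$. Whether $R(Q_n,Q_n)=O(n)$ has been open since Axenovich and Walzer began the study of this quantity. We answer the question in the negative by proving that $R(Q_n,Q_n)\geq c\,n^{4/3}$ for a universal constant $c>0$. The earlier lower bounds, the latest of which is due to Ivan and Wessels, are linear in $n$.
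\end{abstract}

\maketitle

\section{Introduction}

Write $Q_N$ for the family of all subsets of $\{1,\dots,N\}$ ordered by inclusion, that is, for the hypercube regarded as a poset. A map $\phi:Q_n\to Q_N$ is an {\it embedding} if
$$
S\subseteq T\quad\Longleftrightarrow\quad \phi(S)\subseteq\phi(T),
$$
and the image of an embedding is a {\it copy} of $Q_n$. The {\it poset Ramsey number} $R(Q_m,Q_n)$ is the least $N$ such that every blue/red coloring of the elements of $Q_N$ contains a blue copy of $Q_m$ or a red copy of $Q_n$. Its systematic study began with the following estimates of Axenovich and Walzer.

\begin{theorem*}[\cite{AW}]
For all $m,n\geq1$ one has $m+n\leq R(Q_m,Q_n)\leq mn+m+n$.
\end{theorem*}

The central problem in the area is the order of growth in the diagonal case. The upper bound was lowered by Lu and Thompson \cite{LT}, and then to $n^2-(1-o(1))n\log_2 n$ by Axenovich and Winter \cite{AWi}. The lower bound was raised to $2n+1$ by Cox and Stolee \cite{CS} and by Bohman and Peng \cite{BP}, and to $2.02n$ by Winter \cite{W}. Ivan and Wessels \cite{IW} increased the constant to $2.7$. To our knowledge this is the best bound prior to the present note, and it was not known whether $R(Q_n,Q_n)/n$ is bounded. For the hypercube regarded as a {\it graph}, the analogous linear bound is a conjecture of Burr and Erd\H os, a proof of which is given in the recent preprint \cite{OAI}.

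In rough terms, the colorings of \cite{W,IW} are built in two stages.
\begin{itemize}
\item[\bf(I)] The levels of $Q_N$ are divided into windows, and each window receives a background color.
\item[\bf(II)] A sparse random family of {\it pivots} is chosen, and the sets of a window which lie above (or below) a pivot are recolored. A copy of $Q_n$ in the background color is forced to run into a recolored cone, and must then jump over it.
\end{itemize}
There is a heuristic reason why this gives only constant factors. The cone above a pivot expands very quickly. If cones of height $w$ are to remain sparse, then the pivots must be so rare that it takes about $w$ steps to reach one. The jump is then comparable with the number of steps spent on provoking it.

We get past this obstacle by using slowly expanding cones, arranged on many scales. Our main result is

\begin{theorem}\label{thmain}
There are universal constants $n_0,c>0$ such that for all $n\geq n_0$ and $1\leq m\leq n$,
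$$
R(Q_m,Q_n)\geq c\,m\,n^{1/3}.
$$
\end{theorem}

\begin{Remark*}
The proof gives $c=1/250$. We have not tried to optimize this value.
\end{Remark*}

Taking $m=n$, we obtain

\begin{cor}
For every $n\geq n_0$ one has $R(Q_n,Q_n)\geq c\,n^{4/3}$. In particular, $R(Q_n,Q_n)$ is not $O(n)$.
\end{cor}

The plan of the proof has a parallel in Tikhomirov's work \cite{Tik} on the graph Ramsey number of the hypercube. That paper exhibits a random host made of homogeneous {\it blocks}, on which the standard embedding scheme fails. It then treats a general host by a trichotomy, according to whether the candidate sets of an embedding are {\it condensed} on a small part of the host or spread out. In \cite{Tik} every alternative produces an embedding. Our argument runs in the opposite direction: we build a block-structured random coloring, and show that a monochromatic copy can neither be spread over many blocks nor be condensed on a few. No result of \cite{Tik} is needed. Recoloring random cones is the idea of \cite{W,IW}, and each of our families of blocks is a random monotone DNF in the spirit of Talagrand \cite{Tal}.

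\medskip

Let us describe the argument informally for $m=n$. There are two parameters, $b$ and $j$. Divide the levels into windows of length $bj$. A block consists of the sets in a window which contain a given {\it root}. Unlike a pivot, a root is much smaller than the sets in its window, so the share of a level taken by a block grows slowly. We choose the roots at random, in such a way that the blocks have density only $n^{-\Theta(j)}$ throughout the window. Still, every set can be enlarged to contain a root by adding $j$ elements from any prescribed pool of size $n/2$. These blocks are blue and the background is red. On top of them we paint red blocks, turned upside down, in windows of half the length. Then come blue blocks in windows of a quarter of the length, and so on until the length is $j$.

Every copy of $Q_n$ has a set $X$ of $n$ coordinates on which it is the identity. Given a monochromatic copy, we walk along a chain in it, changing the coordinates from $X$. At each point one of the following occurs.
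\begin{itemize}
\item[(a)] The point owes its color to a block whose root meets $X$. One step then leaves this block for good. This is the non-condensed case. It accounts for $O(N/j)$ steps, since no chain of $Q_N$ meets more blocks than that.
\item[(b)] The point owes its color to a block whose root avoids $X$, so that a large part of the copy may be condensed in the block. A chain meets only $O(Nb/n)$ such blocks. Because of the blocks on the next scale, each of them accounts for only $O(j)$ steps.
\item[(c)] The point has the background color. Then $j$ steps lead into a blue block, and the background is unavailable for the rest of the window. This accounts for $O(N/b)$ steps.
\end{itemize}
Hence $n=O(N/j+Nbj/n+N/b)$, and the choice $b\asymp j\asymp n^{1/3}$ gives $N=\Omega(n^{4/3})$.

\medskip

The note is organized as follows. Section~\ref{s:not} contains the notation and two elementary lemmas. In Section~\ref{s:block} we define block systems and the colorings associated with them. In Section~\ref{s:reg} we single out three properties of a block system and verify them for a random one. In Section~\ref{s:tri} we carry out the walk described above and deduce Theorem~\ref{thmain}.

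\section{Notation and preliminaries}\label{s:not}

We write $[N]=\{1,\dots,N\}$, and $\overline A=[N]\setminus A$ for $A\subseteq[N]$. The family of subsets of a set $X$ is denoted by $2^X$. A {\it maximal chain} in $Q_N$ is a sequence $Z=(Z_0\subset Z_1\subset\dots\subset Z_N)$ with $|Z_h|=h$. There are $N!$ maximal chains, and every chain is contained in one of them.

The first lemma is due to Axenovich and Walzer \cite{AW}. We include the short proof.

\begin{lemma}\label{l:coord}
Let $\psi:Q_d\to Q_N$ be an embedding. Then there are distinct elements $x_1,\dots,x_d\in[N]$ such that for all $i\in[d]$ and $S\subseteq[d]$, we have $x_i\in\psi(S)$ if and only if $i\in S$.
\end{lemma}
\begin{proof}
Since $\{i\}\not\subseteq[d]\setminus\{i\}$, we can choose $x_i\in\psi(\{i\})\setminus\psi([d]\setminus\{i\})$. If $i\in S$, then $x_i\in\psi(\{i\})\subseteq\psi(S)$. If $i\notin S$, then $\psi(S)\subseteq\psi([d]\setminus\{i\})$, so $x_i\notin\psi(S)$. Taking $S$ to be a singleton shows that the $x_i$ are distinct.
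\end{proof}

The only probabilistic estimates we need are the following.

\begin{lemma}\label{l:tail}
Let $\xi$ be a finite sum of independent Bernoulli variables. Then $\Prob\{\xi=0\}\leq\exp(-\Exp\,\xi)$. If $\Exp\,\xi\leq\lambda\leq1$, then $\Prob\{\xi>x\}\leq\lambda^x$ for every real $x>0$.
\end{lemma}
\begin{proof}
The first bound follows from $1-p\leq e^{-p}$. For the second, let $s=\lceil x\rceil$. A union bound over the $s$--sets of summands gives $\Prob\{\xi\geq s\}\leq(\Exp\,\xi)^s/s!\leq\lambda^x$.
\end{proof}

\section{Block-structured colorings}\label{s:block}

Let $k,j,M$ be positive integers, and put
$$
b:=2^{k-1},\qquad N:=Mbj-1.
$$
For $t\in[k]$, split the set of levels $\{0,1,\dots,N\}$ into consecutive intervals of length $2^{k-t}j$. We call these intervals {\it $t$--bands}, and a {\it band} is a $t$--band for some $t\in[k]$. The following facts are immediate.
\begin{itemize}
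\item There are $M$ $1$--bands, each of length $bj$. Every $k$--band has length $j$.
\item For $t<k$, every $t$--band is the union of two $(t+1)$--bands. The total number of bands is less than $2Mb$.
\item The reflection $h\mapsto N-h$ takes $t$--bands to $t$--bands.
\end{itemize}

\begin{defi}
A {\bf block system with parameters $(k,j,M)$} assigns to every band $I$ a family $\F_I$ of subsets of $[N]$, called {\bf roots}. The {\bf block} of a root $C\in\F_I$ is the family $\{A\subseteq[N]:\ C\subseteq A,\ |A|\in I\}$. A set $A$ is {\bf $t$--covered} if it lies in the block of some $C\in\F_I$, where $I$ is the $t$--band containing $|A|$.
\end{defi}

\begin{defi}
Fix a block system. The {\bf depth} $D(A)$ of a set $A\subseteq[N]$ is the largest $t\in[k]$ such that
\begin{itemize}
\item either $t$ is odd and $A$ is $t$--covered,
\item or $t$ is even and $\overline A$ is $t$--covered.
\end{itemize}
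If there is no such $t$, then $D(A):=0$. In the {\bf associated coloring} of $Q_N$, sets of odd depth are blue and sets of even depth are red.
\end{defi}

The next lemma allows us to treat the two colors simultaneously.

\begin{lemma}\label{l:normal}
Suppose that the associated coloring contains a monochromatic copy of $Q_d$. Then there are a $d$--element set $X\subseteq[N]$, an embedding $\psi:2^X\to Q_N$ and a function $\tau:2^X\to\{0,1,\dots,k\}$ such that for every $S\subseteq X$:
\begin{itemize}
\item[(i)] $\psi(S)\cap X=S$;
\item[(ii)] if $\tau(S)\geq1$, then $\psi(S)$ is $\tau(S)$--covered;
\item[(iii)] if $\tau(S)<k$, then $\overline{\psi(S)}$ is not $(\tau(S)+1)$--covered.
\end{itemize}
If the copy is blue, then $\tau$ can be chosen so that it never vanishes.
\end{lemma}
\begin{proof}
Let $\phi:Q_d\to Q_N$ be an embedding with monochromatic image.

If the image is blue, put $\psi:=\phi$ and $\tau(S):=D(\phi(S))$. Then $\tau(S)$ is odd and $\tau(S)+1$ is even, so (ii) and (iii) follow from the definition of depth.

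If the image is red, put
$$
\psi(S):=\overline{\phi([d]\setminus S)},\qquad \tau(S):=D\big(\phi([d]\setminus S)\big).
$$
Then $\psi$ is again an embedding. Let $A:=\phi([d]\setminus S)$, so that $t:=\tau(S)=D(A)$ is even. If $t\geq 1$, then $\overline A=\psi(S)$ is $t$--covered. If $t<k$, then $A=\overline{\psi(S)}$ is not $(t+1)$--covered, because $t+1$ is odd and exceeds $D(A)$. Thus (ii) and (iii) hold.

In both cases we apply Lemma~\ref{l:coord} to $\psi$ and identify $[d]$ with $X:=\{x_1,\dots,x_d\}$. This gives (i).
\end{proof}

\section{Regular block systems}\label{s:reg}

We now list the properties of a block system that will be used.

\begin{defi}\label{d:reg}
Let $m\geq2j$. A block system with parameters $(k,j,M)$ is {\bf $m$--regular} if the following three conditions hold.
\begin{itemize}
\item[(P1)] For every band $I$, every set $A$ with $|A|\in I$, and every $Y\subseteq\overline A$ with $|Y|\geq m/2$, there are a $j$--element set $J\subseteq Y$ and a root $C\in\F_I$ with $C\subseteq A\cup J$.
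\item[(P2)] For every maximal chain $Z$, there are at most $m/8$ pairs $(I,C)$ such that $I$ is a band, $C\in\F_I$, and $C\subseteq Z_{\max I}$.
\item[(P3)] For every maximal chain $Z$ and every $X\subseteq[N]$, there are at most $m/(8j)$ pairs $(I,C)$ such that $I$ is a band, $C\in\F_I$, and
$$
|Z_{\max I}\cap X|\geq m/2,\qquad C\subseteq Z_{\max I}\setminus X.
$$
\end{itemize}
\end{defi}

\begin{Remark}
Condition (P1) says that blocks are easy to reach. Condition (P2) says that a chain meets few of them, and (P3) says that it meets far fewer whose roots avoid a given large set.
\end{Remark}

\begin{lemma}[Existence of regular systems]\label{l:exist}
There is a universal constant $n_0$ with the following property. Let $n\geq n_0$ and $m\leq n$, and assume that $k\geq1$ and $b=2^{k-1}$ satisfy
\begin{equation}\label{e:b}
2^{11}b^3n^2\leq m^3<2^{14}b^3n^2.
\end{equation}
Set $j:=\lceil16bn/m\rceil$ and $M:=\lfloor n/(8j)\rfloor$. Then $m\geq 2j$, $Mj\geq n/9$, and there exists an $m$--regular block system with parameters $(k,j,M)$.
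\end{lemma}
\begin{proof}
We assume throughout that $n$ is large.

\medskip

{\bf Relations between the parameters.}
By \eqref{e:b}, we have $n^{1/3}/26\leq bn/m\leq n^{1/3}/12$. Also $16bn/m\leq j\leq32bn/m$. It follows that
\begin{equation}\label{e:par}
\tfrac12n^{1/3}\leq j\leq3n^{1/3},\qquad bj\leq mn^{-1/3},\qquad b^2j\leq\frac{32b^3n}{m}\leq\frac{m^2}{64n}.
\end{equation}
In particular $j\geq24$, $m\geq12n^{2/3}\geq2j$, and $Mj\geq n/8-j\geq n/9$. The number of bands is less than $2Mb\leq bn/(4j)\leq n$. Finally, $N\leq bn/8$ and $b\leq n^{1/3}$, so $2N\leq n^{4/3}$ and
\begin{equation}\label{e:union}
N!\,2^N\leq(2N)^N\leq n^{bn/6}.
\end{equation}

\medskip

{\bf The random system.}
Define $\mu,\gamma>0$ by
$$
\mu:=n^{-j/6},\qquad 1+\gamma:=n^{1/(12b)}.
$$
For every band $I$ and every $C\subseteq[N]$ with $|C|\leq\max I+j$, include $C$ in $\F_I$ with probability
$$
p_I(C):=\mu\,\gamma^{|C|}(1+\gamma)^{-\max I},
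$$
independently for all pairs $(I,C)$. Larger sets are not included. These numbers are indeed probabilities, since $p_I(C)\leq\mu(1+\gamma)^j\leq n^{-j/12}$. By the binomial theorem, for every $A$ with $|A|\leq\max I$,
\begin{equation}\label{e:mean}
\sum_{C\subseteq A}p_I(C)=\mu\,(1+\gamma)^{|A|-\max I}.
\end{equation}

\medskip

{\bf Condition (P1).}
Fix $I,A,Y$ as in (P1). Let $\xi$ be the number of roots $C\in\F_I$ such that $C\setminus A$ is a $j$--element subset of $Y$. Every set $C$ of this form has size at most $\max I+j$. Since $\max I-|A|\leq bj$, identity \eqref{e:mean} gives
$$
\Exp\,\xi=\binom{|Y|}{j}\gamma^j\,\mu\,(1+\gamma)^{|A|-\max I}
\geq\Big(\frac{m\gamma}{2j}\Big)^{j}\,n^{-j/6}\,n^{-j/12}.
$$
We have $\gamma\geq\ln(1+\gamma)=(\ln n)/(12b)$, so by \eqref{e:par},
$$
\frac{m\gamma}{2j}\geq\frac{m\ln n}{24\,bj}\geq n^{1/3}.
$$
Therefore $\Exp\,\xi\geq n^{j/12}\geq n^2$, and Lemma~\ref{l:tail} gives $\Prob\{\xi=0\}\leq\exp(-n^2)$. There are at most $n\,3^N$ triples $(I,A,Y)$, and $N\leq n^{4/3}$. Hence (P1) fails with probability $o(1)$.

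\medskip

{\bf Condition (P2).}
Fix a maximal chain $Z$, and let $\xi$ be the number of pairs counted in (P2). It is a sum of independent Bernoulli variables. By \eqref{e:mean}, each band contributes $\mu$ to its mean, so $\Exp\,\xi\leq n\mu\leq n^{-j/8}$. By Lemma~\ref{l:tail} and the inequality $jm\geq16bn$,
$$
\Prob\{\xi>m/8\}\leq n^{-jm/64}\leq n^{-bn/4}.
$$
By \eqref{e:union}, condition (P2) fails with probability at most $n^{-bn/12}$.

\medskip

{\bf Condition (P3).}
Fix $Z$ and $X$, and let $\xi$ be the number of pairs counted in (P3). If $|Z_{\max I}\cap X|\geq m/2$, then $|Z_{\max I}\setminus X|\leq\max I-m/2$. Thus, by \eqref{e:mean},
$$
\Exp\,\xi\leq n\mu\,(1+\gamma)^{-m/2}\leq n^{-m/(24b)}.
$$
Lemma~\ref{l:tail} and the last inequality in \eqref{e:par} give
$$
\Prob\{\xi>m/(8j)\}\leq n^{-m^2/(192\,bj)}\leq n^{-bn/3}.
$$
By \eqref{e:union}, condition (P3) fails with probability at most $n^{-bn/6}$.

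\medskip

The three failure probabilities sum to less than one, so an $m$--regular system exists.
\end{proof}

\section{The trichotomy}\label{s:tri}

In this section we show that the coloring associated with a regular system has no large monochromatic cubes. The argument is deterministic.

\begin{prop}\label{p:main}
Consider an $m$--regular block system with parameters $(k,j,M)$, and let $n\geq\max(m,8jM)$. Then the associated coloring of $Q_N$ contains neither a blue copy of $Q_m$ nor a red copy of $Q_n$.
\end{prop}
\begin{proof}
Suppose otherwise. Let $d:=m$ if there is a blue copy of $Q_m$, and $d:=n$ if not. Take $X,\psi,\tau$ from Lemma~\ref{l:normal}, applied to the corresponding copy of $Q_d$.

\medskip

{\bf The walk.}
We construct sets $X=S_0\supsetneq S_1\supsetneq\cdots$, and stop as soon as $|S_r|<d/2$. Suppose that $S_r$ has been defined and $|S_r|\geq d/2$. In particular, $|S_r|\geq m/2\geq j$. Write
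$$
A_r:=\psi(S_r),\qquad t_r:=\tau(S_r).
$$
If $t_r\geq1$, let $I_r$ be the $t_r$--band containing $|A_r|$. Using Lemma~\ref{l:normal}(ii), fix a root $C_r\in\F_{I_r}$ with $C_r\subseteq A_r$. Step $r$ is of exactly one of three kinds:
\begin{itemize}
\item[(a)] $t_r\geq1$ and $C_r\cap X\neq\emptyset$;
\item[(b)] $t_r\geq1$ and $C_r\cap X=\emptyset$;
\item[(c)] $t_r=0$.
\end{itemize}

In a step of kind (a) we have $C_r\cap X\subseteq A_r\cap X=S_r$. We obtain $S_{r+1}$ from $S_r$ by deleting one element of $C_r\cap X$.

In a step of kind (b) or (c) we set $S_{r+1}:=S_r\setminus J_r$, where $J_r$ is a $j$--element subset of $S_r$ chosen as follows. If $t_r=k$, it is arbitrary. If $t_r<k$, let $I_r'$ be the $(t_r+1)$--band containing $|\overline{A_r}|$. Since $S_r\subseteq A_r$, we may apply (P1) to the band $I_r'$, the set $\overline{A_r}$ and $Y:=S_r$. This yields $J_r\subseteq S_r$ and a root
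\begin{equation}\label{e:trap}
C_r'\in\F_{I_r'},\qquad C_r'\subseteq\overline{A_r}\cup J_r.
\end{equation}

The sets $A_r$ form a decreasing chain. Let $Z$ be a maximal chain containing it, so that $A_r\subseteq Z_{\max I_r}$ whenever $t_r\geq1$. By Lemma~\ref{l:normal}(i), an element deleted at step $r$ belongs to no set $A_s$ with $s>r$.

\medskip

{\bf No repetitions in a band.}
We claim that for every $0\leq t<k$ and every $(t+1)$--band $I$, there is at most one step $r$ of kind (b) or (c) with $t_r=t$ and $|A_r|\in I$.

Indeed, let $r<s$ be two such steps. The reflection $h\mapsto N-h$ preserves $(t+1)$--bands, so $|\overline{A_s}|$ lies in the same $(t+1)$--band as $|\overline{A_r}|$, namely in $I_r'$. Moreover, $A_s\subseteq A_r\setminus J_r$, so \eqref{e:trap} gives
$$
C_r'\subseteq\overline{A_r}\cup J_r\subseteq\overline{A_s}.
$$
Thus $\overline{A_s}$ is $(t+1)$--covered. Since $t_s=t$, this contradicts Lemma~\ref{l:normal}(iii), and the claim follows.

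\medskip

{\bf Steps of kind (a).}
If step $r$ is of kind (a), then it deletes an element of $C_r$. Hence $C_r\not\subseteq A_s$ for all $s>r$, and the roots $C_r$ used at these steps are pairwise distinct. Each pair $(I_r,C_r)$ satisfies $C_r\subseteq Z_{\max I_r}$. By (P2), there are at most $m/8$ steps of kind (a). Together they delete at most $m/8$ elements.

\medskip

{\bf Steps of kind (b).}
If step $r$ is of kind (b), then
$$
|Z_{\max I_r}\cap X|\geq|S_r|\geq m/2,\qquad C_r\subseteq Z_{\max I_r}\setminus X.
$$
By (P3), at most $m/(8j)$ different bands occur as $I_r$ at such steps.

Each band occurs at most twice. For a $t$--band with $t<k$, this follows from the claim, because the band is a union of two $(t+1)$--bands. A $k$--band occurs at most once, because it has length $j$ and $|A_{r+1}|\leq|A_r|-j$. Hence the steps of kind (b) delete at most $2j\cdot m/(8j)=m/4$ elements.

\medskip

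{\bf Steps of kind (c).}
If the copy is blue, then $\tau$ never vanishes and there are no such steps. If it is red, the claim with $t=0$ shows that there is at most one such step for each of the $M$ $1$--bands. These steps delete at most $jM\leq n/8$ elements.

\medskip

In the blue case, the walk deletes at most $m/8+m/4<d/2$ elements. In the red case, it deletes at most $m/8+m/4+n/8\leq d/2$ elements. But the walk starts from a set of size $d$ and ends at a set of size less than $d/2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
Let $n_0$ be as in Lemma~\ref{l:exist}, and let $n\geq n_0$ and $1\leq m\leq n$.

If $m^3<2^{11}n^2$, then $mn^{1/3}\leq13n$. The theorem then follows from the trivial bound $R(Q_m,Q_n)\geq n$, which is witnessed by the all-red coloring.

Otherwise, there is a $k\geq1$ such that $b=2^{k-1}$ satisfies \eqref{e:b}. Let $j$ and $M$ be as in Lemma~\ref{l:exist}, and take an $m$--regular block system with parameters $(k,j,M)$. Since $8jM\leq n$, Proposition~\ref{p:main} applies. It gives a coloring of $Q_N$, with $N=Mbj-1$, that has no blue copy of $Q_m$ and no red copy of $Q_n$. The same is true of its restriction to $Q_{N'}$ for every $N'\leq N$. By \eqref{e:b} we have $b\geq mn^{-2/3}/26$, and therefore
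$$
R(Q_m,Q_n)\geq Mbj\geq\frac{bn}{9}\geq\frac{m\,n^{1/3}}{250}.\qedhere
$$
\end{proof}

\begin{Remark}[What remains open]
Theorem~\ref{thmain} rules out linear growth, but it does not determine the order of $R(Q_n,Q_n)$, which now lies between $n^{4/3}$ and $n^2$. In particular, the conjecture of Lu and Thompson \cite{LT} that $R(Q_n,Q_n)=o(n^2)$ is not affected. Our proof uses the assumption that copies are induced, through Lemma~\ref{l:coord}. It gives no bound for the variant with non-induced copies studied in \cite{CS}.
\end{Remark}

\end{document}
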